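\documentclass[10pt]{amsart}
\usepackage[hmargin=32mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
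\newcommand{\fu}{\mathfrak u}
\newcommand{\wt}{\widetilde}
\newcommand{\ql}{q_{\mathrm{long}}}
\newcommand{\qs}{q_{\mathrm{short}}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\DL}{\mathrm{DL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Coherent Springer Theory with Unequal Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ben-Zvi, Chen, Helm and Nadler realized the one-parameter affine Hecke algebra, in characteristic zero, as the derived endomorphism algebra of a coherent Springer sheaf. We prove this for arbitrary unequal parameters, over any Noetherian ring, for every root datum with no component of type $F_4$ or $G_2$. The derived category of modules therefore embeds in ind-coherent sheaves on an explicit stack, compatibly with parabolic induction.

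In types $F_4$ and $G_2$ we determine exactly when such a realization exists over a field, among all Springer sheaves built from a reductive group and an equivariant family of linear equations. Put $p=2$ for $F_4$ and $p=3$ for $G_2$. A realization exists if and only if the characteristic is $p$ or $\ql\in\{\qs^{\pm1},\qs^{\pm p}\}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the coherent Springer correspondence of Ben-Zvi, Chen, Helm and Nadler \cite{BCHN} to affine Hecke algebras with independent parameters and arbitrary coefficients, and determines how far such an extension can go. The results are stated in Sections \ref{s:main} and \ref{s:exc}, after a review of the algebras and their known realizations.

\subsection{Affine Hecke algebras}

Let $k$ be a Noetherian commutative ring. Fix a reduced based root datum, with lattice $\Lambda$, roots $\Phi\subset\Lambda$ and Weyl group $W$. Write $\alpha_s$ for the root of a simple reflection $s$.

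\begin{defn}
Choose $q_s\in k^\times$ for each simple reflection, with $q_s=q_{s'}$ if $s$ and $s'$ are conjugate. Choose $r_s\in k$, with $r_s=q_s-1$ unless $\alpha_s^\vee\in2\Lambda^\vee$. The \emph{affine Hecke algebra} $\cH$ is generated by $k[\Lambda]$ and elements $T_s$, subject to the braid relations, to $(T_s+1)(T_s-q_s)=0$, and to
\[
T_s\,a-s(a)\,T_s=\big(q_s-1+r_se^{\alpha_s}\big)\frac{a-s(a)}{1-e^{2\alpha_s}},\qquad a\in k[\Lambda].
\]
\end{defn}

This is the Bernstein presentation of \cite[\S3]{Lu}, written for the opposite base. The elements $T_w$, $w\in W$, form a basis of $\cH$ over $k[\Lambda]$ on either side, and their $k$-span is the finite Hecke algebra $\cH^f$. Write $q_w$ for the product of the $q_s$ along a reduced expression of $w$. The \emph{anti-spherical module} is $M^{\rm asp}=\mathrm{sgn}\otimes_{\cH^f}\cH$, where $\mathrm{sgn}(T_s)=-1$.

A component of $\Phi$ with two root lengths carries two parameters $\ql$ and $\qs$. The root datum of $\mathrm{SO}_{2n+1}$ carries the further parameter $r_s$.

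\subsection{Geometric realizations}

Suppose first that all $q_s$ equal $q$ and all $r_s$ equal $q-1$. Kazhdan and Lusztig \cite{KL} and Ginzburg (see \cite{CG}) identified $\cH$ with the equivariant $K$-theory of the Steinberg variety. The main theorem of \cite{BCHN}, a form of which was conjectured by Hellmann \cite{He}, turns this into a statement about sheaves.

\begin{thm}[{\cite[Theorems 1.7 and 1.9]{BCHN}}]\label{t:BCHN}
Let $G$ be a complex reductive group, and let $\cH$ be its one-parameter affine Hecke algebra over $\C[q^{\pm1}]$. Consider the derived stack
\[
\{(g,q,N)\in G\times\Gm\times\fg:\Ad(g)N=qN\}/(G\times\Gm),
\]
and let $\cS$ be the pushforward of the structure sheaf of the analogous stack for a Borel subgroup and its nilradical. Then $\REnd(\cS)\simeq\cH$. The resulting embedding of $D(\cH)$ in ind-coherent sheaves is compatible with the anti-spherical module and with parabolic induction. The same holds for fixed $q$, not a root of unity, without the $\Gm$-equivariance.
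\end{thm}

Later work has concentrated on the stack of Langlands parameters of a local field. Zhu \cite{Zh} proves the tame categorical local Langlands correspondence for unramified groups over $\overline{\mathbb Q}_\ell$, and treats the unipotent part modulo $\ell$ under restrictions on $\ell$. Helm, Solleveld and Xu \cite{HSX} embed the generic Bernstein blocks of many quasi-split groups. Bertoloni Meli and Koshikawa \cite{BK} prove the vanishing of higher self-extensions for generalized coherent Springer sheaves in characteristic zero, and Propp \cite{Pr} shows that $\cS$ lies in degree zero. Unequal parameters do occur in \cite{Zh,HSX}, but they are prescribed powers of the size of a residue field.

Independent parameters have been reached in $K$-theory. Kato \cite{Ka} realized the three-parameter algebra using his exotic nilpotent cone. Antor \cite{An} realized the two-parameter algebras, including those of types $F_4$ and $G_2$, using groups in characteristic $2$ or $3$. We know of no previous version of Theorem \ref{t:BCHN} with independent parameters.

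\subsection{Coherent Springer theory with unequal parameters}\label{s:main}

We replace the equation $\Ad(g)N=qN$ by an arbitrary equivariant family of linear equations.

\begin{defn}\label{d:datum}
A \emph{Springer datum} over $k$ consists of the following.
\begin{enumerate}
\item A pinned split reductive group $G\supset B\supset T$, and an automorphism $\theta$ of $G$ induced by a finite order automorphism of its based root datum.
\item A split reductive group $\wt G$ with a central quotient map $\wt G\to G$. It acts on $G$ by $h\cdot g=\bar hg\theta(\bar h)^{-1}$, where $\bar h$ is the image of $h$. We write $\wt B,\wt T$ for the preimages of $B,T$.
\item A representation $V$ of $\wt G$, finitely generated and projective over $k$, and a $\wt G$-equivariant morphism $\varphi:G\to\End(V)$.
\item A cocharacter $\lambda$ of $\wt T$ whose image in $T$ is $\theta$-fixed and strictly dominant.
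\end{enumerate}
Let $V^+$ and $V^0$ be the parts of $V$ of positive and of zero $\lambda$-weight. The \emph{stack of parameters} and its Borel version are the derived zero loci
\begin{align*}
\cX&=\{(g,v)\in G\times V:\varphi(g)v=0\text{ in }V\}/(\wt G\times\Gm),\\
\cX_B&=\{(b,v)\in B\times V^+:\varphi(b)v=0\text{ in }V^+\}/(\wt B\times\Gm),
\end{align*}
where $\Gm$ scales $V$. The \emph{coherent Springer sheaf} $\cS\in\Coh(\cX)$ is the pushforward of $\cO_{\cX_B}$ along the proper map $\cX_B\to\cX$. We write $\cX^\circ$ and $\cS^\circ$ for the versions without $\Gm$.
\end{defn}

Theorem \ref{t:BCHN} concerns the datum with $k=\C[q^{\pm1}]$, $\theta=1$, $\wt G=G$, $V=\fg$ and $\varphi(g)=q-\Ad(g)$. Our main result is as follows. Here and below, $p=2$ for a component of type $F_4$ and $p=3$ for a component of type $G_2$.

\begin{thm}[Theorem \ref{t:embed}, Proposition \ref{p:exist}]\label{t:A}
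Let $\cH$ be any affine Hecke algebra over a Noetherian ring $k$. For each component of type $F_4$ or $G_2$, assume that $\ql\in\{\qs,\qs^p\}$ or that $p=0$ in $k$. Then there is an explicit Springer datum over $k$ with the following properties.
\begin{enumerate}
\item $\REnd_{\cX}(\cS)$ is concentrated in degree zero and is isomorphic to $\cH$.
\item The functor $\DL=-\otimes_\cH\cS:D(\cH)\to\IndCoh(\cX)$ is fully faithful.
\item $\RHom(\cS,\cO_\cX)\simeq M^{\rm asp}$. If all $q_s-1$ and $\sum_wq_w$ are units, then $\DL(M^{\rm asp})\simeq\cO_\cX$.
\item $\DL$ intertwines induction from parabolic subalgebras with parabolic induction of coherent sheaves.
\end{enumerate}
If all $q_s-1$ are units, the same statements hold for $\cS^\circ$ on $\cX^\circ$.
\end{thm}

In the absence of $F_4$ and $G_2$ there is thus no condition on the parameters, the isogeny type or the characteristic. One may take $k=\Z[q_s^{\pm1},r_s]$ with the free parameters as indeterminates.

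\begin{exmp}
The three-parameter algebra is realized on the stack
\[
\big\{(g,N,v)\in\Sp(E)\times\ext^2E\times E:\ gN=\ql N,\ \ (g^2-rg-\qs)v=0\big\}\big/(\Sp(E)\times\Gm),
\]
where $E$ is symplectic of rank $2n$. This is a variant of Kato's representation $\ext^2E\oplus E\oplus E$, in which the two copies of $E$ have been merged by means of a quadratic equation.
\end{exmp}

Theorem \ref{t:A} rests on a computation valid for every Springer datum (Theorem \ref{t:basis}). The complex $\REnd(\cS)$ always lies in degree zero. It is free over $R=k[X^*(T)^\theta]$, with a basis indexed by the $\theta$-fixed Weyl group, and the basis elements act on $R$ with explicit leading terms.

\subsection{The exceptional types}\label{s:exc}

One would like to drop the hypothesis on $F_4$ and $G_2$. This is impossible, whatever group, representation and equations are used. We say that a Springer datum \emph{realizes} $\cH$ if there is an isomorphism of $k$-algebras $\End(\cS)\simeq\cH$ which carries $R$ onto $k[\Lambda]$ and matches the simple reflections acting on these two rings.

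\begin{thm}[Section \ref{s:nogo}]\label{t:B}
An affine Hecke algebra over a field $k$ is realized by a Springer datum if and only if each component of type $F_4$ or $G_2$ satisfies
\[
\operatorname{char}k=p\qquad\text{or}\qquad\ql\in\{\qs^{\pm1},\ \qs^{\pm p}\}.
\]
\end{thm}

In particular, for generic parameters the special characteristic used by Antor is forced. The negative assertion concerns the sheaves of Definition \ref{d:datum}, which are induced from a torus. It does not exclude other sheaves, such as those induced from cuspidal objects in \cite{BK}, and we do not construct a substitute for generic $F_4$ or $G_2$ in characteristic zero.

\subsection{Methods}

The proof in \cite{BCHN} takes the categorical trace of Bezrukavnikov's equivalence \cite{Be}. We use neither traces nor an automorphic category. Grothendieck duality expresses $\REnd(\cS)$ as the cohomology of an explicit complex on the Steinberg stack of the \emph{group} $G$. A weight estimate reduces this cohomology to contributions from torus fixed points, and each contribution is a Koszul computation valid over any ring. The algebra is then recognized from its action on $R$.

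Several of these ideas have precedents. The weight estimate for local cohomology is of the kind used by Teleman \cite{Te} and Halpern-Leistner \cite{HL}. Bruhat filtrations and weights appear in characteristic zero in the spectral geometric lemma of \cite{BK}, and in Eberhardt's work on Bott--Samelson varieties \cite{Eb}. Recognizing a Hecke algebra from its polynomial representation follows \cite{CG,GKV}.

For Theorem \ref{t:B} we choose a point $t\in T$ whose stabilizer contains $\SL_2$. The kernel of $\varphi(t)$ is a representation of $\SL_2$ with a nonzero weight divisible by $p$. Outside characteristic $p$ it must have further weights, and these tie the two parameters together.

\subsection{Assumptions and notation}

Stacks, fiber products and functors on sheaves are derived. Tensor products and restrictions of explicit complexes of vector bundles are taken term by term. We write $\Coh$ for bounded complexes with coherent cohomology, and $\IndCoh$ for its ind-completion. The category $D(\cH)$ is the derived category of right modules. The symbols $\Hom$ and $\End$ denote $H^0$ of $\RHom$ and $\REnd$. We write $\doteq$ for equality up to a unit of $R$.

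\section{Endomorphisms of coherent Springer sheaves}

In this section we compute $\REnd(\cS)$ for an arbitrary Springer datum. The result is Theorem \ref{t:basis}.

\subsection{Background}

\subsubsection{Twisted Weyl groups}\label{s:fold}

Put $\Lambda=X^*(T)^\theta$ and $R=k[\Lambda]=\cO(T)^{\wt T}$. Let $T_0\subset\wt T$ be the subtorus generated by the cocharacters with $\theta$-fixed image in $T$. It contains the image of $\lambda$ and fixes $T\subset G$ pointwise. Let $\cB=G/B$, let $U$ be the unipotent radical of $B$, and let $\fu,\fu^-$ be the sums of the positive and of the negative root spaces.

Let $W$ be the group of $\theta$-fixed elements of the Weyl group of $G$. We use the following standard facts \cite[\S11]{St}. The group $W$ acts faithfully on $\Lambda$. It is a Coxeter group, with one simple reflection for each $\theta$-orbit of simple roots, and its reduced expressions are length-additive in the full Weyl group. Its elements have $\theta$-fixed representatives in the simply connected cover of the derived group. An \emph{admissible order} is a total order on $W$ refining the Bruhat order. For each simple reflection $s$ there is one that begins with $1,s$.

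Consider a $\theta$-stable union of components of the Dynkin diagram in which no orbit contains two adjacent nodes. For a $\theta$-orbit $O$ of roots belonging to it, and $a\in O$, put
\[
\alpha=\sum_{a'\in O}a'\in\Lambda,\qquad\bar\alpha=a|_{T_0},\qquad\alpha^\natural=\sum_{a'\in O}a'^\vee\in X_*(T_0).
\]
Thus $\alpha|_{T_0}=|O|\bar\alpha$. The $\alpha$ form a reduced root system with coroots $a^\vee|_\Lambda$, and the $\bar\alpha$ form one with coroots $\alpha^\natural$. Each is in bijection with the set of orbits, and each has the corresponding factor of $W$ as Weyl group. For $A_{2n-1}$ and $E_6$ with $\theta$ of order two, and $D_4$ with $\theta$ of order three, the $\alpha$ form systems of types $B_n$, $F_4$ and $G_2$. In these cases the larger orbits give the long $\alpha$ and the short $\bar\alpha$.

Let $R'$ be the localization of $R$ at all non-zero-divisors. The elements of $W$, as maps $R\to R'$, are linearly independent over $R'$. Indeed, choose $\chi\in\Lambda$ with trivial stabilizer and evaluate on the powers of $e^\chi$. The resulting Vandermonde determinant is a product of non-zero-divisors $e^{y\chi}-e^{y'\chi}$.

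\subsubsection{Weights}

Unless a torus is specified, \emph{weight} means $\lambda$-weight. The ring $\cO(B)$ has weights $\le0$, and its part of weight zero is $\cO(T)$. By equivariance, $\varphi|_B$ therefore does not lower weights in $V$. In particular it preserves $V^+$, as was implicit in Definition \ref{d:datum}.

\begin{lemma}\label{l:B}
Let $N$ be a bounded below complex of $\wt B$-modules whose cohomology has no positive weights. Then $R\Gamma(\wt B,N)\simeq N^{\wt T}$.
\end{lemma}

\begin{proof}
We may assume that $N$ is a module. Then $R\Gamma(\wt B,N)$ is the complex of $\wt T$-invariants in the normalized cochain complex $N\otimes\mathfrak m^{\otimes\bullet}$ of $U$, where $\mathfrak m\subset\cO(U)$ is the augmentation ideal. Since $\mathfrak m$ has negative weights, only degree zero survives.
\end{proof}

It follows that $R\Gamma(\cX,\cS)=R\Gamma(\cX_B,\cO)=R\Gamma(\wt B,\cO(B))=R$. So $R$ maps to $\cE:=\End(\cS)$, and $\cE$ acts on $R$, extending the multiplication of $R$.

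\begin{lemma}\label{l:nak}
Let $C$ be a ring graded by weights, and let $\mathfrak a$ be a homogeneous ideal such that $C/\mathfrak a$ has weights $\le0$. Let $\bar C$ be the quotient of $C/\mathfrak a$ by its negative part. Let $F$ be a complex of finitely generated graded projective $C$-modules such that the positive weight part of $F\otimes_C\bar C$ is contractible. If $N$ is a graded $\mathfrak a$-power torsion module with negative weights, then $F\otimes_CN$ is acyclic in weights $\ge0$.
\end{lemma}

\begin{proof}
Since the terms of $F$ are flat, we may assume $\mathfrak aN=0$. Then the subspaces $N_{\le j}$ are submodules. The complex $F\otimes_C(N_{\le j}/N_{\le j-1})=(F\otimes_C\bar C)\otimes_{\bar C}N_j$ is acyclic in weights $>j$. In any given weight and cohomological degree, $F\otimes_CN_{\le j}$ vanishes for $j\ll0$, by finite generation.
\end{proof}

\subsection{The Steinberg stack}

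Put $Y=G/\wt G$ and
\[
Y_B=B/\wt B=\{(g,x)\in G\times\cB:g\theta(x)=x\}/\wt G,
\]
and let $\rho:Y_B\to Y$ be the projection. The scheme in braces is the preimage of the diagonal under the smooth map $(g,x)\mapsto(x,g\theta(x))$. Its normal bundle is thus the tangent bundle of $\cB$, so the relative dualizing sheaf of $\rho$ is trivial. We normalize the trivialization so that the Jacobian of $\rho$ is the function
\[
J(g,x)=\det(1-g\theta\mid T_x\cB),\qquad J\in\Gamma(Y_B,\cO)=R.
\]

For a proper map of finite Tor-dimension, the right adjoint of pushforward is pullback tensored with the relative dualizing complex, compatibly with arbitrary base change; see \cite[Chapter 4]{Li} and \cite[\S6.4.2]{SAG}. By descent this applies to representable maps of stacks. Hence $\rho^*$ is right adjoint to $\rho_*$, linearly over $\QCoh(Y)$ and after any base change. The counit comes from a map $\operatorname{tr}:\rho_*\cO\to\cO$. Over the open set where $\rho$ is \'etale, $\operatorname{tr}(a)$ is the usual trace of $a/J$.

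Let $\cZ=Y_B\times_YY_B$, with projections $\rho_1,\rho_2$. Moving the second flag to the base point gives
\[
\cZ=\St/\wt B,\qquad\St=\{(b,x)\in B\times\cB:b\theta(x)=x\}.
\]
Locally $\St$ is cut out by $\dim\cB$ equations. Over a geometric point of $\Spec k$, the part of $\St$ lying over a Schubert cell $C_w$ is empty unless $w\in W$. If $w\in W$ it has dimension $\dim B$, because its fibers over $C_w$ are cosets of stabilizers in $B$. So the equations form a regular sequence, and $\St$ is a classical scheme.

For $w\in W$, the scheme $\St$ contains $T\times\{wB\}$. We denote restriction to it by a subscript $w$. The following localization statement is proved in Appendix \ref{s:app}.

\begin{prop}\label{p:loc}
Fix an admissible order. Let $\cF$ be a bounded below complex of vector bundles of finite rank on $\cZ$. Suppose that for each $w\in W$ the positive weight part of $\cF_w$ is a contractible complex of $\cO(T)$-modules.
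\begin{enumerate}
\item $R\Gamma(\cZ,\cF)$ has an increasing filtration indexed by $W$, with graded pieces $(\cF_w)^{\wt T}$. It is natural in $\cF$ and linear over $R\subset\cO(B)$.
\item Let $\cF=\cO$, and let $h$ lie in step $w$ of the filtration, with class $a\in R$ in the graded piece. Then $h_y=0$ for $y>w$, and $h_w=a\cdot\det(1-\Ad(t)\theta\mid\fu^-\cap w\fu^-)$.
\end{enumerate}
\end{prop}

\subsection{A Koszul--Tate resolution}

Let $\cV$ be a vector bundle with an endomorphism $\varphi$. The derived kernel of $\varphi$ is the relative spectrum of the Koszul algebra
\[
\cA=\Sym(\cV^*)\otimes\ext(\cV^*[1]),\qquad d\epsilon_\xi=v_{\varphi^*\xi}.
\]
Here $v_\xi$ and $\epsilon_\xi$, for $\xi\in\cV^*$, are the generators of cohomological degrees $0$ and $-1$. Let $\cV_1,\cV_2$ be $\varphi$-stable subbundles, with Koszul algebras $\cA_1,\cA_2$, and let $\cI=\ker(\cV^*\to\cV_1^*)$. Following Tate \cite{Ta}, put
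\[
\cP=\cA\otimes\ext(\cI[1])\otimes\Div(\cI[2]),\qquad d\eta_\xi=v_\xi,\quad d\zeta_\xi=\epsilon_\xi-\eta_{\varphi^*\xi}\quad(\xi\in\cI).
\]
The $\eta_\xi$ are exterior variables of degree $-1$, and the $\zeta_\xi$ are divided power variables of degree $-2$. We give all four kinds of generators \emph{scaling degree} one.

The map $\cP\to\cA_1$ that kills the new variables is a quasi-isomorphism. To see this, filter by the total degree in $\epsilon$ and $\zeta$, which removes $\varphi$ from the differentials. After locally splitting $\cI\subset\cV^*$, the associated graded of $\cP$ is that of $\cA_1$ tensored with the complexes $\Sym(\cI)\otimes\ext(\cI[1])$ and $\ext(\cI[1])\otimes\Div(\cI[2])$. Both of these resolve $\cO$, over any base.

Thus the derived sheaf of homomorphisms from $\cA_1$ to $\cA_2$ is
\[
\cK=\mathcal Hom_\cA(\cP,\cA_2)=\cA_2\otimes\ext(\cI^*[-1])\otimes\Sym(\cI^*[-2]).
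\]
Its parts $\cK^{(n)}$ of scaling degree $n$ are complexes of vector bundles of finite rank, bounded below uniformly in $n$. Evaluation at $1\in\cP$ defines $\operatorname{ev}:\cK^{(0)}\to\cO$.

\begin{lemma}\label{l:kos}
Suppose that the base is affine and that each $\cV_i$ is $0$ or $\cV$.
\begin{enumerate}
\item[(a)] If $\cV_1=\cV_2=\cV$, then $\cK=\cA$.
\item[(b)] If $\cV_1=\cV$ and $\cV_2=0$, then $\cK=\cO$.
\item[(c)] If $\cV_1=0$ and $\cV_2=\cV$, there is a natural graded homotopy equivalence $\cK\to\cO$. Under it, $\operatorname{ev}$ is multiplication by $\det\varphi$.
\item[(d)] If $\cV_1=\cV_2=0$, then $\cK=\ext(\cV[-1])\otimes\Sym(\cV[-2])$. If $\varphi$ is invertible, this is acyclic in nonzero scaling degrees.
\end{enumerate}
In cases {\rm(a)}, {\rm(b)} and {\rm(d)}, we have $\cK^{(0)}=\cO$ and $\operatorname{ev}$ is the identity.
\end{lemma}

\begin{proof}
Cases (a) and (b) are immediate. In (d) the differential is, up to sign, the Koszul differential of $\varphi$.

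For (c), let $m$ be the rank of $\cV$ and put $S=\Sym(\cV^*)$. Taking the component of top degree in $\epsilon$ identifies $\cK$ with $\mathcal Hom_S(\cP,S)\otimes\det\cV^*[m]$. Let $K=S\otimes\ext(\cV^*[1])$ be the Koszul resolution of $\cO$ on the variables $\eta$. There is a map of dg $S$-algebras $\cP\to K$ which fixes $\eta_\xi$, sends $\epsilon_\xi$ to $\eta_{\varphi^*\xi}$, and kills the positive divided powers. Both sides are projective resolutions of $\cO$ over $S$, so it is a homotopy equivalence. Hence
\[
\cK\simeq\mathcal Hom_S(K,S)\otimes\det\cV^*[m]\simeq K\simeq\cO,
\]
and all these are homotopy equivalences over the affine base. The generator is the $\cA$-linear map $u:\cP\to\cA$ whose top $\epsilon$-component is the top $\eta$-component of $\cP\to K$. In a local basis, $u(\epsilon_1\cdots\epsilon_m)=u(1)\epsilon_1\cdots\epsilon_m$, while $\epsilon_1\cdots\epsilon_m$ maps to $\det\varphi\cdot\eta_1\cdots\eta_m$ in $K$. So $u(1)=\det\varphi$.
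\end{proof}

We apply this construction on $\cZ$. Take $\cV$ to be the bundle attached to $V$. At $(b,x)\in\St$, take $\cV_1=xV^+$ and $\cV_2=V^+$.

\begin{prop}\label{p:dual}
There are isomorphisms
\[
\REnd(\cS)\simeq R\Gamma(\cZ,\cK^{(0)}),\qquad\REnd(\cS^\circ)\simeq\bigoplus_{n\in\Z}R\Gamma(\cZ,\cK^{(n)}),
\]
under which left multiplication by $R$ is multiplication by $R\subset\cO(B)$. An element $h\in\cE$ acts on $a\in R$ by
\begin{equation}\label{e:action}
h\cdot a=\sum_{y\in W}\operatorname{ev}(h)_y\;y(a/J).
\end{equation}
\end{prop}

\begin{proof}
Sheaves on $\cX$ are graded modules over the Koszul algebra $\cA$ on $Y$. In these terms $\cS=\rho_*\cA^+$, where $\cA^+$ is the Koszul algebra of $V^+$ on $Y_B$. Duality and base change give
\[
\RHom_\cA(\rho_*\cA^+,\rho_*\cA^+)=\RHom_{\cA}(\cA^+,\rho^*\rho_*\cA^+)=\RHom_{\cA}(\rho_1^*\cA^+,\rho_2^*\cA^+),
\]
which is $R\Gamma(\cZ,\cK^{(0)})$. For $\cS^\circ$, replace the target by the sum of its shifts in scaling degree. Cohomology commutes with this sum, because the $\cK^{(n)}$ are uniformly bounded below.

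These adjunctions are compatible with forgetting the action of $\cA$ and passing to scaling degree zero. That operation sends $\cS$ to $\rho_*\cO$, and $h$ to the endomorphism of $\rho_*\cO$ with kernel $\operatorname{ev}(h)$. So $h\cdot a$ is the trace of $\operatorname{ev}(h)\rho_1^*a$ along $\rho_2$.

We compute this trace over the schematically dense open subset of $T$ where $1-\Ad(t)\theta$ is invertible on $\fu\oplus\fu^-$. Over a geometric point $t$ of this set, the fiber of $\rho$ is a projective scheme on which $\lambda$ acts with fixed points $yB$, $y\in W$. At these points $J$ is nonzero, so they are isolated and $\rho$ is \'etale there. Every irreducible component of the fiber contains a fixed point, so there are no other points. Finally, $a/J$ takes the value $y(a/J)(t)$ at $(t,yB)$. This gives \eqref{e:action}.
\end{proof}

\subsection{A basis of the endomorphism algebra}

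Let $V=\bigoplus_\mu V_\mu$ be the decomposition under $T_0$. For $t\in T$ the operator $\varphi(t)$ preserves each $V_\mu$. Define elements of $R$ by
\[
f_\mu=\det(\varphi(t)\mid V_\mu),\qquad
e_w=\prod_{\langle\lambda,\mu\rangle>0\ge\langle w\lambda,\mu\rangle}f_\mu,\qquad
d_w=\det(1-\Ad(t)\theta\mid\fu\cap w\fu^-).
\]
Equivariance gives $w(f_\mu)=f_{w\mu}$. Each $d_w$ is a product of factors $1\pm e^\chi$ with $\chi\neq0$, so it is a non-zero-divisor.

\begin{thm}\label{t:basis}
Consider any Springer datum over $k$, and fix an admissible order.
\begin{enumerate}
\item $\REnd(\cS)$ is concentrated in degree zero. As a left $R$-module, $\cE$ has a basis $(b_w)_{w\in W}$ such that $b_w$ acts on $R$ by an operator
\[
\frac{e_w}{d_w}\,w+\sum_{y<w}a_{y,w}\,y,\qquad a_{y,w}\in R'.
\]
In particular the action is faithful if all $e_w$ are non-zero-divisors.
\item If $\varphi|_T$ is invertible on $V^0$, then $\REnd(\cS^\circ)\simeq\cE$.
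\end{enumerate}
\end{thm}

\begin{proof}
Over $T\times\{wB\}$ we have $\cV_1=wV^+$ and $\cV_2=V^+$. So $\cK_w$ is the tensor product, over $\mu$, of the complexes of Lemma \ref{l:kos} for $V_\mu$. In the factor for $\mu$, the part of scaling degree $n$ has weight $-n\langle\lambda,\mu\rangle$.

In case (a) we have $n\ge0$ and $\langle\lambda,\mu\rangle>0$. In case (d) we have $n\le0$ and $\langle\lambda,\mu\rangle\le0$. In cases (b) and (c) the factor is homotopy equivalent to $\cO(T)$. Hence the positive weight part of $\cK_w$ is contractible, and the part of weight zero is equivalent to
\begin{equation}\label{e:zero}
\cO(T)\otimes\ext(V^0[-1])\otimes\Sym(V^0[-2]).
\end{equation}
In scaling degree zero this is $\cO(T)$. Case (c) occurs exactly for the $\mu$ in the product $e_w$, so $\operatorname{ev}$ acts on this copy of $\cO(T)$ as multiplication by $e_w$.

By Propositions \ref{p:loc} and \ref{p:dual}, $\REnd(\cS)$ has a filtration whose graded pieces are copies of $R$ in degree zero. Let $b_w$ lift the generator of the piece indexed by $w$. Proposition \ref{p:loc}(2) shows that $\operatorname{ev}(b_w)_y=0$ for $y>w$, and that
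\[
\operatorname{ev}(b_w)_w=e_w\det(1-\Ad(t)\theta\mid\fu^-\cap w\fu^-)=e_w\,w(J)/d_w.
\]
Now (1) follows from \eqref{e:action}. Under the hypothesis of (2), the complex \eqref{e:zero} is acyclic in nonzero scaling degrees. So $R\Gamma(\cZ,\cK^{(n)})=0$ for $n\ne0$.
\end{proof}

\section{Realizing affine Hecke algebras}

In this section we prove Theorem \ref{t:A}. We first give a criterion for $\cE$ to be a prescribed affine Hecke algebra, and then construct data that satisfy it.

\subsection{Generators}

Call a Springer datum \emph{rooted} if every $T_0$-weight of $V$ is a rational multiple, possibly zero, of the restriction of a root of $G$. In that case $V^0$ is the $T_0$-weight space $V_0$.

\begin{prop}\label{p:gen}
Suppose that the datum is rooted and that $e_s$ is a non-zero-divisor for each simple reflection $s$. Then $\cE$ acts faithfully on $R$, and is generated by $R$ and the operators
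\[
\tau_s=\frac{e_s}{d_s}(1-s).
\]
\end{prop}

\begin{proof}
Let $w=s_1\cdots s_n$ be reduced, and put $w_i=s_1\cdots s_i$. The pairing of a root with $w_i\lambda$ changes sign at most once as $i$ increases. As the datum is rooted, the same holds for each $T_0$-weight of $V$. Therefore
\begin{equation}\label{e:mult}
e_w=\prod_iw_{i-1}(e_{s_i}),\qquad d_w=\prod_iw_{i-1}(d_{s_i}).
\end{equation}
In particular the action is faithful, by Theorem \ref{t:basis}.

For an admissible order beginning with $1,s$, we have $b_s=(e_s/d_s)s+a_{1,s}$. Since $b_s\cdot1$ lies in $R$, the operator $\tau_s=(b_s\cdot1)-b_s$ lies in $\cE$. By \eqref{e:mult}, the product $\tau_{s_1}\cdots\tau_{s_n}$ has leading term $\pm(e_w/d_w)w$ for any admissible order. These products are therefore related to the basis $(b_w)$ by a triangular matrix over $R$ with diagonal entries $\pm1$.
\end{proof}

Now let $\cH$ be an affine Hecke algebra. For a root $\alpha$ conjugate to $\alpha_s$, put $q_\alpha=q_s$ and
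\[
c_\alpha=\frac{q_s+r_se^\alpha-e^{2\alpha}}{1-e^{2\alpha}}.
\]
If $r_s=q_s-1$, this is $(q_s-e^\alpha)/(1-e^\alpha)$. By the defining relations, $T_s+1$ acts on the left module $\cH\otimes_{\cH^f}\mathrm{sgn}=k[\Lambda]$ as $c_{\alpha_s}(1-s)$. The coefficient of $w$ in the action of $T_w$ is $(-1)^{\ell(w)}\prod c_\alpha$, over the positive $\alpha$ with $w^{-1}\alpha$ negative. This is a non-zero-divisor, so the module is faithful.

\begin{defn}
A Springer datum is \emph{adapted} to $\cH$ if it is rooted, if $X^*(T)^\theta$ with its simple reflections is identified with the lattice of $\cH$ with its simple reflections, and if $e_s/d_s=c_{\alpha_s}$ for all $s$.
\end{defn}

For example, the datum of Theorem \ref{t:BCHN} is adapted to the one-parameter algebra, over any $k$.

\subsection{The embedding}

Fix a datum adapted to $\cH$. A set $I$ of simple reflections determines a subalgebra $\cH_I$, generated by $R$ and the $T_s$ for $s\in I$. It also determines a $\theta$-stable standard parabolic subgroup $P$ with Levi factor $M$. Choose a dominant cocharacter $\lambda_P$ of $T_0$ defining $P$. Let $V_P$ and $V_M$ be the parts of $V$ of $\lambda_P$-weight $\ge0$ and $0$.

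Restricting $\varphi$ to $(M,V_M)$ gives a Springer datum adapted to $\cH_I$, with stack $\cX_M$ and sheaf $\cS_M$. Define $\cX_P$ from $(P,V_P)$ as in Definition \ref{d:datum}. In the correspondence
\[
\cX_M\xleftarrow{\ \nu_P\ }\cX_P\xrightarrow{\ \pi_P\ }\cX,
\]
the map $\pi_P$ is proper. The map $\nu_P$ has finite Tor-dimension, being the composite of the inclusion of a derived zero locus and a smooth map. So \emph{parabolic induction} $\Eis_P=\pi_{P*}\nu_P^*$ preserves $\Coh$ and extends to $\IndCoh$.

\begin{thm}\label{t:embed}
For a Springer datum adapted to $\cH$, the following hold.
\begin{enumerate}
\item $\REnd(\cS)\simeq\cH$, by an isomorphism that is the identity on $R$.
\item $\DL=-\otimes_\cH\cS:D(\cH)\to\IndCoh(\cX)$ is fully faithful.
\item $\RHom(\cS,\cO_\cX)\simeq M^{\rm asp}$. If $f_0$ and $\sum_wq_w$ lie in $k^\times$, then $\cO_\cX$ is a summand of $\cS$ and $\DL(M^{\rm asp})\simeq\cO_\cX$.
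\item $\Eis_P\circ\DL_M\simeq\DL\circ(-\otimes_{\cH_I}\cH)$.
\end{enumerate}
If $f_0\in k^\times$, the same statements hold on $\cX^\circ$.
\end{thm}

\begin{proof}
By Proposition \ref{p:gen}, $\cE$ and $\cH$ act faithfully on $R$ with the same image, and $\tau_s=T_s+1$. With Theorem \ref{t:basis} this proves (1). Part (2) follows because $\cS$ is compact in $\IndCoh(\cX)$.

\medskip
We next treat the anti-spherical module. Form the complex $\cK$ on $Y_B$, with $\cV_1$ given by $V^+$ and $\cV_2$ by $V$. Duality gives $\RHom(\cS,\cO_\cX)=R\Gamma(Y_B,\cK^{(0)})$. Over $T$ only cases (a) and (c) of Lemma \ref{l:kos} occur, the latter for $\langle\lambda,\mu\rangle\le0$. Apply Lemma \ref{l:nak} with $C=\cO(B)$, $\mathfrak a=0$ and $N=C_{<0}$, and then Lemma \ref{l:B}. We find that $R\Gamma(Y_B,\cK^{(n)})=0$ for $n\ne0$, and that $\RHom(\cS,\cO_\cX)$ is a free right $R$-module on one generator $\psi$ of degree zero. As in \eqref{e:action}, the map induced by $\psi$ on global sections, followed by restriction to $T$, is
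\begin{equation}\label{e:psi}
a\longmapsto\sum_{y\in W}y(aF/J),\qquad F=\prod_{\langle\lambda,\mu\rangle\le0}f_\mu.
\end{equation}

We claim that $\psi\tau_s=0$, for any datum as in Proposition \ref{p:gen}. Suppose first that $F$ is a non-zero-divisor. Then an element of $\psi R$ is determined by its effect on global sections. Both $Fe_s$ and $Jd_s$ are $s$-invariant, so the terms for $y$ and $ys$ cancel when \eqref{e:psi} is applied to $\tau_sa$. This proves the claim in that case. In general, replace $k$ by $k[\hbar]$ and $\varphi$ by $\varphi+\hbar$, so that all $f_\mu$ become monic in $\hbar$. Restriction to $\hbar=0$ commutes with the complexes $\RHom$ in question, since it is the cone of $\hbar$. It takes $\tau_s$ to $\tau_s$ and $\psi$ to $\psi$, and the claim follows.

Thus $\psi T_s=-\psi$. The resulting map $M^{\rm asp}\to\psi R$ sends a free generator over $R$ to a free generator, so it is an isomorphism.

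For the remaining assertion of (3), note that $F/J=f_0\prod_{\alpha<0}c_\alpha$ by \eqref{e:mult}. We use Macdonald's identity
\[
\sum_{y\in W}y\Big(\prod_{\alpha<0}c_\alpha\Big)=\sum_{w\in W}q_w.
\]
To verify it, let $w_0$ be the longest element and put $\varepsilon=\sum_w(-1)^{\ell(w)}q_{w_0}q_w^{-1}T_w$. Then $(T_s+1)\varepsilon=0$ for all $s$, so $\varepsilon$ acts on $R$ as $a\mapsto\sum_yy(ca)$ for some $c\in R'$. The coefficient of $w_0$ gives $c=\prod_{\alpha<0}c_\alpha$, and evaluating at $a=1$ gives the identity.

Hence the composite of the unit $\cO_\cX\to\cS$ with $\psi$ is an invariant function on $G$ whose restriction to $T$ is $f_0\sum_wq_w$. An invariant function on $G$ is determined by this restriction. Indeed $\Gamma(Y_B,\cO)=R$, and $\rho$ is a finite \'etale cover of an open subset of $G$ that is dense in every fiber over $\Spec k$. Under our hypotheses the composite is therefore a unit, and $\cO_\cX$ is a summand of $\cS$. So $\cO_\cX\simeq\DL(\RHom(\cS,\cO_\cX))\simeq\DL(M^{\rm asp})$.

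\medskip
For (4), since the datum is rooted, $V^+$ is the preimage of $V_M^+$ under $V_P\to V_M$. Also $B$ is the preimage of $B\cap M$ under $P\to M$. Hence $\cX_B=\cX_P\times_{\cX_M}\cX_{B\cap M}$, and base change gives $\Eis_P(\cS_M)\simeq\cS$. The natural transformation $R\Gamma(\cX_M,-)\to R\Gamma(\cX,\Eis_P(-))$, evaluated on $\cS_M$, is the identity of $R$. So the homomorphism $\cH_I\to\cH$ induced by $\Eis_P$ respects the faithful actions on $R$, and is the standard inclusion. The two functors in (4) preserve colimits, send $\cH_I$ to $\cS$, and induce the same map to the discrete algebra $\REnd(\cS)$. They are therefore isomorphic.

Finally, let $f_0\in k^\times$. Pullback to $\cX^\circ$ commutes with $\Eis_P$. It preserves $\REnd(\cS)$ by Theorem \ref{t:basis}(2), and $\RHom(\cS,\cO)$ by the vanishing for $n\neq0$ noted above.
\end{proof}

\subsection{Construction of the data}

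\begin{prop}\label{p:exist}
Under the hypothesis of Theorem \ref{t:A}, there is a Springer datum adapted to $\cH$ for which $f_0$ is a product of elements $q_s-1$.
\end{prop}

\begin{proof}
Products of adapted data are adapted to tensor products of algebras. We first remove the factors with a parameter $r_s$, then treat the other components, and finally adjust the lattice.

\medskip
\emph{Divisible coroots.} Suppose $\alpha_s^\vee\in2\Lambda^\vee$. Then $\alpha_s$ is the short simple root $\varepsilon_n$ of a component $B_n$, $n\ge1$, with roots $\pm\varepsilon_i\pm\varepsilon_j$ and $\pm\varepsilon_i$. The halves of the coroots of the $\varepsilon_i$ lie in $\Lambda^\vee$ and are dual to the $\varepsilon_i$. So $\bigoplus\Z\varepsilon_i$ is a direct factor of the root datum. For this factor take $\wt G=G=\Sp(E)$ with $E$ of rank $2n$, $\theta=1$, and
\[
V=\ext^2E\oplus E,\qquad\varphi(g)=(\ql-\ext^2g)\oplus(\qs+r_sg-g^2),
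\]
omitting the first summand if $n=1$. The lattice and the simple reflections are the required ones. The nonzero weights of $V$ are $\pm\varepsilon_i\pm\varepsilon_j$ and $\pm\varepsilon_i$, each with multiplicity one. For the last simple reflection,
\[
e_s=\qs+r_se^{\varepsilon_n}-e^{2\varepsilon_n},\qquad d_s=1-e^{2\varepsilon_n}.
\]
For the others, $e_s=\ql-e^{\alpha_s}$ and $d_s=1-e^{\alpha_s}$. Here and below, $\lambda$ is the sum of the positive coroots.

\medskip
\emph{The other components.} We may now assume that $r_s=q_s-1$ for all $s$. To each component of $\Phi$ we attach a simply connected pinned group with an automorphism $\theta$, whose orbit sums of roots (Section \ref{s:fold}) form that component. We also give a representation $V$ and an equivariant map $\varphi$ which factors through the adjoint group. Unless it is specified, $\theta=1$.
\begin{enumerate}
\item[(i)] \emph{Equal parameters $q$.} Take the group of the given type, $V=\fg$ and $\varphi(g)=q-\Ad(g)$.

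\item[(ii)] \emph{Type $C_n$.} Take $\Sp(E)$, $V=\ext^2E\oplus E$ and
\[
\varphi(g)=(\qs-\ext^2g)\oplus(\ql-g^2).
\]
This is invariant under translation by the center. On the $\varepsilon_i$-weight space of $E$, the operator $\varphi(t)$ is $\ql-e^{2\varepsilon_i}$.

\item[(iii)] \emph{Type $B_n$.} Take $\SL(E)$ with $E$ of rank $2n$, and let $\theta$ be its pinned involution. Put $\mathsf n(g)=g\theta(g)$, $V=\ext^2E\oplus E$ and
\[
\varphi(g)=(\ql-\ext^2\mathsf n(g))\oplus(\qs-\mathsf n(g)).
\]
We have $\mathsf n(hg\theta(h)^{-1})=h\mathsf n(g)h^{-1}$, and $\mathsf n$ factors through the adjoint group because $\theta$ inverts the center. Let $\chi_1,\dots,\chi_{2n}$ be the weights of $E$. For $i\le n$ put $\varepsilon_i=\chi_i+\theta\chi_i=\chi_i-\chi_{2n+1-i}$. The orbit sums of roots are $\pm\varepsilon_i\pm\varepsilon_j$ and $\pm\varepsilon_i$. The $T_0$-weights of $E$ are $\pm\frac12\varepsilon_i|_{T_0}$, and $\mathsf n(t)$ acts on the corresponding lines by $e^{\pm\varepsilon_i}$.

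\item[(iv)] \emph{Type $F_4$ or $G_2$ with $\ql=\qs^p$.} Take $E_6$ or $D_4$ with $\theta$ of order $p$, $V=\fg$ and $\varphi(g)=\qs-\Ad(g)\theta$. An orbit $O$ of simple roots with sum $\alpha$ contributes the determinant $\qs^{|O|}-e^\alpha$.

\item[(v)] \emph{Type $F_4$ or $G_2$ with $p=0$ in $k$.} Take the group of the given type. Over $\mathbb F_p$, the kernel $\fg_{\rm sh}\subset\fg$ of the differential of the special isogeny \cite[\S10]{St} is a submodule whose nonzero weights are the short roots. Following \cite{An}, take $V=\fg_{\rm sh}\oplus\fg/\fg_{\rm sh}$, extended to $k$. Put $\varphi(g)=(\qs-g)\oplus(\ql-g)$.
\end{enumerate}
In each case there is exactly one nonzero $T_0$-weight of $V$ on the ray through each root of the component, and there are no others. The descriptions above give $e_s=q_s-e^{\alpha_s}$ and $d_s=1-e^{\alpha_s}$. On $V_0$, the operator $\varphi(t)$ is a direct sum of scalars $q_s-1$, except in (iv). There it is $\qs-\theta$ on the span of the simple coroots, with determinant $\prod_s(q_s-1)$.

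\medskip
\emph{The lattice.} Let $G_{\rm sc}$ be the product of the groups just chosen, with root lattice $\mathbf Q$ and weight lattice $\mathbf P$. Then $\mathbf Q^\theta$ and $\mathbf P^\theta$ are the root and weight lattices of $\Phi$. Form the pushout
\[
X=(\Lambda\oplus\mathbf Q)/\mathbf Q^\theta,
\]
with $\theta$ acting trivially on $\Lambda$. The quotient $X/\Lambda=\mathbf Q/\mathbf Q^\theta$ is torsion-free and has no nonzero $\theta$-invariants. So $X$ is a lattice and $X^\theta=\Lambda$. The maps $\Lambda\to\mathbf P^\theta$ and $\mathbf Q\to\mathbf P$ give $\theta$-equivariant maps $\mathbf Q\to X\to\mathbf P$, that is, a based root datum with an automorphism.

Let $G$ be the corresponding group and $Z$ its maximal central torus. Put $\wt G=G_{\rm sc}\times Z$. Let $V$ be the sum of the representations above, with $Z$ acting trivially, and pull back $\varphi$ from the adjoint group. This datum is adapted to $\cH$.
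\end{proof}

Theorem \ref{t:A} follows from Theorem \ref{t:embed} and Proposition \ref{p:exist}.

\section{The obstruction in types \texorpdfstring{$F_4$ and $G_2$}{F4 and G2}}\label{s:nogo}

In this section $k$ is a field, and we prove Theorem \ref{t:B}.

Sufficiency follows from the previous section, once we note that $\ql$ may be inverted. Let $\cH'$, with generators $T'_s$, be obtained from $\cH$ by inverting $\ql$ in one component of type $F_4$ or $G_2$. Send $T_s$ to $-\ql T'_s$ for the long simple roots of that component, and keep the other generators. This respects all the relations, and gives an isomorphism $\cH\simeq\cH'$ that is the identity on $k[\Lambda]$.

For necessity, suppose that some Springer datum realizes $\cH$. We do not assume that it is rooted. Fix a component $\Phi_0$ of type $F_4$ or $G_2$, with Weyl group $W_0$, and assume $\operatorname{char}k\ne p$.

\subsection{Recovering weights from the algebra}

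We identify $R$ with $k[\Lambda]$, and thereby the two Weyl groups. The factor $W_0$ corresponds to a $\theta$-orbit of components of the Dynkin diagram of $G$. By the classification of diagram automorphisms, these components have the same type as $\Phi_0$ (the \emph{split case}), or have type $E_6$ or $D_4$ (the \emph{folded case}). So the notation of Section \ref{s:fold} applies to them.

Their orbit sums of roots are exactly the roots in $\Phi_0$, and the functions $e^\alpha$ correspond. Indeed, in types $F_4$ and $G_2$ every coroot takes the value $1$ on some root. So in either description, $e^{\pm\alpha}$ are the generators of the cyclic group $\{s_\alpha(u)/u:u\in R^\times\}$.

For $\mu\in X^*(T_0)$ define $\sigma_\mu:W_0\to\{0,1\}$ by letting $\sigma_\mu(y)=1$ exactly when $\langle y\lambda,\mu\rangle>0$. Then $\sigma_{w\mu}(wy)=\sigma_\mu(y)$. For $\alpha\in\Phi_0$ put
\[
D_\alpha=(q_\alpha-e^\alpha)(q_\alpha-e^{-\alpha}).
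\]

\begin{lemma}\label{l:div}
Let $y\in W_0$, let $s\in W_0$ be simple, and put $\alpha=y\alpha_s$. Then
\[
\prod_{\mu:\ \sigma_\mu(y)\neq\sigma_\mu(ys)}f_\mu\ \doteq\ D_\alpha.
\]
\end{lemma}

\begin{proof}
By equivariance we may take $y=1$, so that the product is $e_s\,s(e_s)$. Here $R'$ is the fraction field of $R$. Inverting the nonzero elements of the central subring $R^W$ turns $\cH$ into the simple algebra $R'\rtimes W$. So every nonzero two-sided ideal of $\cE\simeq\cH$ meets $R$. It follows that $\cE$ acts faithfully on $R$, that all $e_w$ are nonzero, and that the same localization of $\cE$ is $R'\rtimes W$.

The isomorphism $\cE\simeq\cH$ thus extends to an automorphism of $R'\rtimes W$ fixing $R'$. It sends $s$ to $us$ for some $u\in R'$, and $u\,s(u)=1$ because $s^2=1$. Consider the coefficients of $s$ in those elements that lie in $R'\oplus R's$. For $\cE$ they form the module $R\,e_s/d_s$, by Theorem \ref{t:basis}. For $\cH$ they form $R\,c_{\alpha_s}$. Hence $u\,e_s/d_s\doteq c_{\alpha_s}$. Multiply this relation by its image under $s$, and use $d_s\,s(d_s)=(1-e^{\alpha_s})(1-e^{-\alpha_s})$.
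\end{proof}

Only Lemma \ref{l:div} is used from here on, so we may assume that $k$ is algebraically closed. Call a $T_0$-weight $\mu$ of $V$ \emph{active} if $\sigma_\mu$ is not constant and $f_\mu$ is not a unit.

\begin{lemma}\label{l:active}
For each $\alpha\in\Phi_0$ there is exactly one active weight $\mu_\alpha$ with $\sigma_{\mu_\alpha}=\sigma_{\bar\alpha}$, and there are no other active weights. Moreover $f_{\mu_\alpha}\doteq q_\alpha-e^{\pm\alpha}$ for some sign. The $W_0$-equivariant projection of $\mu_\alpha$ to the span of $\{\bar\beta:\beta\in\Phi_0\}$ is a nonzero integer multiple of $\bar\alpha$.
\end{lemma}

\begin{proof}
The roots in $\Phi_0$ are primitive in $\Lambda$. So $D_\alpha$ is a product of two primes, and $D_\alpha,D_\beta$ are coprime unless $\beta=\pm\alpha$.

Let $\mu$ be active, and view $\sigma_\mu$ as a function on Weyl chambers. If it changes across a wall of $\alpha$, then $f_\mu$ divides $D_\alpha$ by Lemma \ref{l:div}. So it changes across only one root hyperplane. The chambers on either side of that hyperplane are connected by galleries which do not cross it. Hence $\sigma_\mu=\sigma_{\bar\alpha}$ for a unique $\alpha$.

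The reflection $s_\alpha$ exchanges the active weights with function $\sigma_{\bar\alpha}$ and those with function $\sigma_{-\bar\alpha}$. Lemma \ref{l:div} now says that $D_\alpha\doteq\prod f_\mu\,s_\alpha(f_\mu)$, where $\mu$ runs over the former. Since $D_\alpha$ has two prime factors, there is exactly one such $\mu$, and $f_\mu$ is one of the two factors.

By uniqueness, $\mu_\alpha$ is fixed by the reflections in the roots of $\Phi_0$ orthogonal to $\alpha$. In types $F_4$ and $G_2$ these roots span the orthogonal complement of $\alpha$. So the projection of $\mu_\alpha$ is $m\bar\alpha$ for some rational $m$. It is nonzero because $\sigma_{\mu_\alpha}$ is not constant. Pairing with a coroot $\gamma^\natural$ that takes the value $1$ on $\bar\alpha$ shows that $m\in\Z$.
\end{proof}

\subsection{A rank one stabilizer}

\begin{proof}[End of the proof of Theorem \ref{t:B}]
Let $\beta,\gamma\in\Phi_0$ be the orbit sums of simple roots at the two ends of the multiple bond, named so that $\bar\beta$ is long and $\bar\gamma$ is short. Then $\langle\gamma^\natural,\bar\beta\rangle=-p$. Put $\mu=\mu_\beta$, with projection $m\bar\beta$. As $\beta$ and $\gamma$ are linearly independent, there is $t\in T(k)$ with
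\[
f_\mu(t)=0,\qquad e^\gamma(t)=1.
\]
In particular $e^\beta(t)=q_\beta^{\pm1}$.

Let $O$ be the orbit of simple roots with sum $\gamma$. Its elements are pairwise non-adjacent, so they define a homomorphism $\prod_{a\in O}\SL_2\to\wt G$. The automorphism $\Ad(t)\theta$ permutes the factors cyclically. Its $|O|$-th power is trivial on them, because $e^\gamma(t)=1$ and $\theta$ preserves the pinning. Its fixed subgroup is therefore a copy of $\SL_2$, with coroot $\gamma^\natural$, which fixes the point $t\in G$.

This $\SL_2$ commutes with $\varphi(t)$. It thus acts on the kernel of $\varphi(t)$ in $\bigoplus_{j\in\Z}V_{\mu+j\bar\gamma}$. This kernel has a composition factor $L$ in which the $\SL_2$-weight $\langle\gamma^\natural,\mu\rangle=-mp$ occurs.

Let $\ell$ be the characteristic of $k$ if this is positive, and $1$ otherwise. By Steinberg's tensor product theorem \cite[II.3.17]{Ja}, a simple $\SL_2$-module of dimension two has highest weight $\ell^i$, and one of dimension three has highest weight $2\ell^i$. Since $\ell\neq p$, we get $\dim L\ge3$ if $p=2$ and $\dim L\ge4$ if $p=3$. The weight spaces of $L$ are lines. Hence there is $\nu=\mu+j\bar\gamma$ with
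\[
f_\nu(t)=0,\qquad\nu\notin\{\mu,s_\gamma\mu\},\qquad\text{and }\langle\gamma^\natural,\nu\rangle\ne0\text{ if }p=3.
\]

We claim that $\sigma_\nu$ is not constant. The weights $\mu,s_\gamma\mu,\nu,s_\gamma\nu$ lie on a line, on which $s_\gamma$ acts by reflection. Suppose first that $\nu$ lies between $\mu$ and $s_\gamma\mu$. The roots $\beta$ and $s_\gamma\beta$ are not proportional, so there is a chamber where $\sigma_\mu$ and $\sigma_{s_\gamma\mu}$ both equal $1$, and one where both equal $0$. By convexity $\sigma_\nu$ takes both values. Otherwise $\mu$ lies between $\nu$ and $s_\gamma\nu$. If $\sigma_\nu$ were constant, then $\sigma_{s_\gamma\nu}$ would be the same constant, and by convexity so would $\sigma_\mu$. This proves the claim.

So $\nu$ is active. By Lemma \ref{l:active}, $\nu=\mu_\delta$ for some $\delta\in\Phi_0$, and $e^\delta(t)=q_\delta^{\pm1}$. The root $\bar\delta$ is proportional to $m\bar\beta+j\bar\gamma$. By the choice of $\nu$, it is not proportional to $\bar\gamma$, $\bar\beta$ or $s_\gamma\bar\beta=\bar\beta+p\bar\gamma$, and for $p=3$ it is not orthogonal to $\bar\gamma$. The list of roots of $B_2$ or $G_2$ leaves only the short roots
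\[
\pm\bar\delta=\bar\beta+i\bar\gamma,\qquad0<i<p.
\]

In the split case all orbits have the same size. Then $\beta$ is long, $\delta$ is short, and $\pm\delta=\beta+i\gamma$. Evaluating at $t$ gives $\ql=\qs^{\pm1}$.

In the folded case the orbits of $\gamma$ and $\delta$ are $p$ times as large as that of $\beta$. Then $\beta$ is short, $\delta$ is long, and $\pm\delta=p\beta+i\gamma$. Evaluating at $t$ gives $\ql=\qs^{\pm p}$.
\end{proof}

\appendix
\section{Proof of the localization statement}\label{s:app}

\begin{proof}[Proof of Proposition \ref{p:loc}]
For $w\in W$ put $\St_w=\St\cap(B\times C_w)$. The unions $\bigcup_{y\le w}\St_y$ are closed and $\wt B$-stable. Cohomology with supports in them filters the complex of $\wt B$-modules $R\Gamma(\St,\cF)$, with graded pieces $\Gamma_w=R\Gamma_{\St_w}(\St,\cF)$. We will identify $\Gamma_w$ with $\cF_w$ in weights $\ge0$, naturally, $R$-linearly and $\wt T$-equivariantly. Part (1) then follows from Lemma \ref{l:B}.

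\medskip
\emph{Equations near a stratum.} Let $\Omega=wU^-B/B$, where $U^-$ is opposite to $U$. Write $wU^-w^{-1}$ as a product of root groups, with the positive roots first. This gives coordinates on $\Omega$ that are $T$-eigenfunctions: $z_1,\dots,z_c$ for the negative roots, and $z'_j$ for the positive roots. The $z_i$ have positive weights, the $z'_j$ have negative weights, and $C_w=\{z=0\}$.

Let $M\subset B\times\Omega$ be the open set where $b\theta(x)\in\Omega$. It is affine, being the preimage of $\Omega\times\Omega$ under the affine map $B\times\cB\to\cB\times\cB$. It is $\wt T$-stable, and the regular sequence $z$ cuts out $B\times C_w$ in it. The subscheme $\St\cap M=\Spec C$ is cut out by the functions
\[
u_i=z_i(x)-z_i(b\theta(x)),\qquad u'_j=z'_j(x)-z'_j(b\theta(x)),
\]
which have the same $\wt T$-characters as $z_i$ and $z'_j$. By the dimension count for $\St$, the Koszul complex $\Kos(u,u')$ resolves $C$, and $\Kos(z,u')$ resolves $C/(z)=\cO(\St_w)$.

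Each $u_i$ vanishes on $B\times C_w$. So $u_i=\sum_ja_{ij}z_j$, with $\wt T$-homogeneous $a_{ij}$. The function $\Delta=\det(a_{ij})$ is $\wt T$-invariant. Differentiating along the $z_j$ at $T\times\{wB\}$ gives
\begin{equation}\label{e:Delta}
\Delta_w=\det(1-\Ad(t)\theta\mid\fu^-\cap w\fu^-).
\end{equation}
The matrix $(a_{ij})$ defines a chain map $\Kos(u)\to\Kos(z)$. By self-duality of Koszul complexes, its transpose is a map $\Kos(z)\to\Kos(u)$ which is $\Delta$ in degree $0$ and the identity in degree $-c$. Tensoring with $\Kos(u')$ gives a chain map
\begin{equation}\label{e:chain}
\Kos(z,u')\longrightarrow\Kos(u,u')
\end{equation}
that lifts multiplication by $\Delta$ from $C/(z)$ to $C$.

\medskip
\emph{The structure sheaf.} Let $\kappa$ be the sum of the weights of the $z_i$. The local cohomology module $H=H^c_{(z)}(\cO(M))$ has an exhaustive filtration whose graded pieces are sums of modules
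\[
\cO(B\times C_w)\,z_1^{-n_1}\cdots z_c^{-n_c},\qquad n_i\ge1.
\]
The ring $\cO(B\times C_w)$ has weights $\le0$, with $\cO(T)$ in weight zero. So $H$ has weights $\le-\kappa$, with one copy of $\cO(T)$ in weight $-\kappa$.

The free generators of either complex in \eqref{e:chain} have weights $\le\kappa$. Equality holds only for the product of the $c$ exterior generators belonging to $z$, respectively $u$. Local cohomology $R\Gamma_{(z)}$ is computed by tensoring these complexes with $H[-c]$. Both resulting complexes have weights $\le0$. In weight zero both consist of $\cO(T)$ in degree zero, and \eqref{e:chain} induces the identity there. Since $R\Gamma_{(z)}(C/(z))=C/(z)$, the cone $Q$ of
\[
\Delta:C/(z)\longrightarrow R\Gamma_{(z)}(C)
\]
has cohomology in negative weights only. We represent $R\Gamma_{(z)}(C)$ by the extended \v Cech complex of $z$. Then $Q$ is a bounded complex of graded $C$-modules, with $(z)$-power torsion cohomology.

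\medskip
\emph{General coefficients.} Put $F=\cF|_{\Spec C}$. By excision, $\Gamma_w=F\otimes_CR\Gamma_{(z)}(C)$. The ring $C/(z)$ has weights $\le0$, and its negative part is the ideal of $T\times\{wB\}$. So Lemma \ref{l:nak} applies to $F$, with $\mathfrak a=(z)$ and $F\otimes_C\bar C=\cF_w$. Apply it to the finitely many cohomology modules of $Q$, and to the negative part of $C/(z)$. It shows that both maps
\[
\Gamma_w\xleftarrow{\ \Delta\ }F\otimes_CC/(z)\longrightarrow\cF_w
\]
are quasi-isomorphisms in weights $\ge0$. This proves (1).

In (2), the function $h$ is supported on $\bigcup_{y\le w}\St_y$, so $h_y=0$ for $y>w$. By the identification just made, $h$ equals $a\Delta$ near $\St_w$. Now \eqref{e:Delta} gives the value of $h_w$.
\end{proof}

\end{document}
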